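\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newenvironment{demo}{\noindent\emph{\textbf{Proof:}}}{\hfill$\square$\medskip}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\Un}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\numberwithin{equation}{section}

\begin{document}

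\title{\bf Exact controllability of the semilinear wave equation without the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation
$$v_{tt}-\Delta v+f(v)=\Un_\omega u$$
on a flat torus of dimension $d\geq2$, where $f$ is an odd polynomial of degree at least three and $\omega$ is an arbitrary non-empty open set. We prove that any two smooth states can be joined exactly, in a time which depends only on $\omega$. The only requirement is that their free evolutions do not blow up too early. In particular, there is no restriction for the defocusing cubic equation in dimension two or three.

The same statement is false for the linear equation as soon as one geodesic stays away from $\omega$. The controllability is thus produced by the nonlinearity: infinitely many nearly parallel waves are sent from $\omega$, and their beats act as a force spread over the whole torus. We also treat some domains with Dirichlet boundary conditions, among them the stadium.
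\end{abstract}

\section{Introduction}

Let $\Omega$ be a compact Riemannian manifold and let $\omega\subset\Omega$ be open. We are interested in the control system
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
v_{tt}-\Delta v+f(v)=\Un_\omega u\quad&\text{in }(0,T)\times\Omega,\\
v=0&\text{on }(0,T)\times\partial\Omega,\\
(v,v_t)(0)=V_0,
\end{array}\right.
\end{equation}
with state $V=(v,v_t)$ and control $u$. The boundary may be empty. Our goal is the following property.
\begin{itemize}
\item[\bf(EC)] There is $T>0$ such that, for all smooth states $V_0$ and $V_1$, some control $u\in L^1((0,T),L^2(\Omega))$ gives $V(T)=V_1$.
\end{itemize}

For linear $f$, the answer is decided by the rays. Exact controllability holds under the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}, which asks that all rays meet $\omega$ within a fixed time. If one ray never meets $\overline\omega$, the beams of Ralston \cite{Ralston} rule out (EC), see Section \ref{sect-disc}. What remains is approximate controllability, and exact controllability of analytic data in analytic geometries \cite{Lebeau}.

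The results for nonlinear $f$ fall into three groups.
\begin{itemize}
\item {\it Small data or slow growth.} Fixed point arguments transfer the linear theorems to small data. They also apply to nonlinearities which are linear up to logarithms, in dimension one or under a multiplier condition. See \cite{Zuazua,Coron,CLM}.
\item {\it Large data under a geometric condition.} For defocusing nonlinearities, stabilisation followed by local control gives exact controllability in a time depending on the size of the data. This is due to Dehman, Lebeau and Zuazua \cite{DLZ}, to Laurent \cite{Laurent} for the critical power, and to Joly and Laurent \cite{JL13} under the sole geometric control condition. In \cite{JL14}, which is the starting point of this work, Joly and Laurent allow several equilibria and move between them inside the attractor of the damped equation. Dehman and Lebeau \cite{DL} obtain a uniform time when the low frequencies of the data are small.
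\item {\it No geometric control condition.} Joly and Laurent \cite{JL20} prove that damped solutions tend to zero as $t\to+\infty$ when the trapping is weak. Approximate controllability is also known for controls which are not confined to a subdomain, see \cite{BDP} and, for a bilinear problem, \cite{BPP}. These results do not give exact controllability.
\end{itemize}
All the exact controllability theorems above handle the high frequencies with the linear equation, and so they inherit its geometric assumptions.

We show here that these assumptions are not necessary for (EC). On a flat torus, (EC) holds for the cubic equation with {\it any} non-empty open set $\omega$. To our knowledge, this is the first exact controllability theorem for smooth solutions of a semilinear wave equation in a geometry where the linear equation does not have this property.

\section{Main results}

We work in dimension $d\geq2$, in one of two settings.
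\begin{itemize}
\item[\bf Case A.] $\Omega=\RR^d/\Gamma$ is a flat torus and $\omega$ is any non-empty open subset.
\item[\bf Case B.] $\Omega=\Omega'\times(0,\pi)$ and $\omega=\omega'\times(0,\pi)$, where $\Omega'$ is a flat torus and $\omega'\subset\Omega'$ is any non-empty open subset. A function is called smooth if its odd $2\pi$-periodic extension in $x_d$ is smooth, and Sobolev norms are those of this extension.
\end{itemize}
We fix a non-zero vector $\va$ in the dual lattice of $\Omega$ (of $\Omega'$ in Case B) and a length $L$ such that
\begin{equation}\label{hyp-L}
\text{every segment of length $L$ parallel to $\theta=\va/|\va|$ meets $\omega$.}
\end{equation}
This is always possible. Indeed, by compactness, \eqref{hyp-L} holds for some $L$ if all the lines of direction $\theta$ are dense in the torus. It persists for nearby directions, and the directions of lattice vectors are dense.

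\begin{theorem}[Global exact controllability]\label{th}
Consider Case A or B. Let $f$ be an odd polynomial of degree $p\geq3$, let $T>7L$ and let $r\in\NN$. Let $V_0$ and $V_1$ be smooth states. Assume that the uncontrolled solution with data $V_0$ is smooth on $[0,L]$ and that the one with data $V_1$ is smooth on $[-L,0]$.

Then there is a control $u$ of class $\Cc^r$, vanishing outside $\omega$, such that \eqref{eq} has a solution of class $\Cc^{r+2}$ on $[0,T]$ with $V(T)=V_1$.
\end{theorem}

The assumption on the uncontrolled solutions holds for all smooth states if $f$ has a positive leading coefficient and either $d=2$ or $d=p=3$. It also holds if $d=3$ and $f(v)=v^5$, by \cite{Grillakis}. In all these cases (EC) is true, in a time independent of $f$. Theorem \ref{th} also covers focusing and supercritical equations. For example, any two smooth equilibria can be joined, whatever their stability.

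The core of the proof is a local statement. It cannot come from linearising at zero, since the linearised equation is in general not exactly controllable, with any loss of derivatives.

\begin{theorem}[Local exact controllability]\label{th-loc}
Consider Case A or B. Let $f$ be odd, analytic near $0$ and not linear. Let $T>3L$ and $r\in\NN$. There are $s_0$ and $\delta>0$ such that any two states of norm at most $\delta$ in $H^{s_0}\times H^{s_0-1}$ are joined in time $T$ by a $\Cc^{r+2}$ solution of \eqref{eq}. The control is of class $\Cc^r$ and vanishes outside $\omega$ and near $t=0$ and $t=T$.
\end{theorem}

Case B gives examples among Euclidean domains, such as a stadium controlled from its two ends, or a rectangle controlled near two opposite sides. The vertical rays of the rectangular part never see the control.

\begin{coro}\label{coro}
Let $\Omega\subset\RR^2$ be a bounded domain containing a rectangle $(a,b)\times(0,\pi)$ whose horizontal sides lie in $\partial\Omega$. Let $\omega=\Omega\setminus([a',b']\times[0,\pi])$, where $a<a'<b'<b$. Let $f$ be an odd polynomial of degree at least $3$ with positive leading coefficient. If $T>7(b'-a')$, any two states in $\Cc_c^\infty(\Omega)^2$ are joined in time $T$ by a classical solution of \eqref{eq}.
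\end{coro}

Let us describe the mechanism for $f(v)=v^3$. By \eqref{hyp-L}, a wave of high frequency moving nearly along $\theta$ can be emitted from $\omega$ and later absorbed there. Take a second lattice vector $\vb$ and three such waves, with wave vectors
$$\lambda\va+j\vb,\qquad\lambda'\va-j\vb,\qquad(\lambda+\lambda')\va-k .$$
The cube of their sum contains a beat with wave vector $k$, whose time frequency can be tuned by choosing $j$. We use one triple for each space-time Fourier mode, and the beats add up to a prescribed force on the whole torus. The difficulty is that all these waves interact, and that they are much larger than their beats. We choose their frequencies so that the unwanted interactions are, mode by mode, either removable from $\omega$ or smaller than the beats.

Several ideas are borrowed. Recovering missing directions from higher order terms is the principle of the power series method and of Coron's return method \cite{Coron}. That three waves can radiate in new directions is known from Beals' self-spreading of singularities \cite{Beals}, and such interactions are used in inverse problems \cite{KLU}. Our frequencies are selected by the usual greedy construction of Sidon sets. The passage from local to global combines the saturation method of Agrachev and Sarychev \cite{AS} with one-phase geometric optics \cite{JR}.

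\section{The framework of the proofs}\label{sect-frame}

Until Section \ref{sect-B} we are in Case A. We write $\Box=\partial_t^2-\Delta$ and $D_{\theta'}=\partial_t+\theta'\cdot\nabla$. The dual lattice is $\Gamma^*=\{k:\ k\cdot\Gamma\subset2\pi\ZZ\}$. A family of functions is {\it bounded in $\Cc^\infty$} if each derivative is bounded uniformly over the family.

\subsection{Cauchy problem}

We only need the classical theory, see \cite{Sogge}. Solutions of class $\Cc^2$ are unique. The existence of a smooth solution on a compact time interval persists under small smooth perturbations of the data, the source and the nonlinearity, and the solution depends continuously on them in $\Cc^\infty$. If $f(0)=0$ and $s_0>s+d/2$, small data in $H^{s_0}\times H^{s_0-1}$ give a solution on $[0,T]$ which is small in $\Cc^s([0,T]\times\Omega)$.

\subsection{Transport and switching of plane waves}

By \eqref{hyp-L} and compactness, there are a non-negative $\chi_0\in\Cc_c^\infty(\omega)$ and a symmetric compact neighbourhood $\Theta\subset\RR^d$ of $\{\theta,-\theta\}$ such that
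$$\int_0^L\chi_0(x+t\theta')\,dt>0\qquad\text{for all }x\in\Omega,\ \theta'\in\Theta .$$
We write $h_1\equiv h_2$ when $h_1=h_2$ for $x\notin\operatorname{supp}\chi_0$, that is, when the difference is a control.

Let $J$ be a compact interval of length greater than $L$, and let $\theta'\in\Theta$. Take a smooth $\chi_1(t)$ supported in $J$ and positive in its interior. Divide $\chi_1(t)\chi_0(x)$ by its integral along the line of direction $(1,\theta')$ through $(t,x)$. We get a smooth function $\chi$ whose integral along each of these lines is $1$. For $h$ compactly supported in time, set
$$\sigma^J_{\theta'}=\int_{-\infty}^t\chi\,,\qquad
\Ic h=\int_{-\infty}^th-\sigma^J_{\theta'}\int_{-\infty}^{+\infty}h\,,$$
all integrals being taken along the same lines. The function $\sigma^J_{\theta'}$ equals $0$ before $J$ and $1$ after $J$, and
\begin{equation}\label{transport}
D_{\theta'}\sigma^J_{\theta'}\equiv0,\qquad D_{\theta'}\Ic h\equiv h .
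\end{equation}
Moreover, $\Ic h$ vanishes outside any time interval which contains $J$ and the time support of $h$. These objects depend smoothly on $\theta'$.

Let $\mu=f'(0)$ and $P=\Box+\mu$. For large $k\in\Gamma^*$, set $\nu_k=\sqrt{|k|^2+\mu}$.

\begin{lemma}\label{lem-switch}
Let $N\geq1$. For large $k\in\Gamma^*$ with $k/\nu_k\in\Theta$, there are functions $\sigma_k^{J,\pm}$, equal to $0$ before $J$ and to $1$ after $J$, such that
$$P\big(\sigma_k^{J,\pm}e^{i(k\cdot x\mp\nu_kt)}\big)\equiv|k|^{-N}\kappa_k^\pm\,e^{i(k\cdot x\mp\nu_kt)},$$
with $\kappa_k^\pm$ supported in $J\times\Omega$. The families $\sigma_k^{J,\pm}$ and $\kappa_k^\pm$ are bounded in $\Cc^\infty$. If $|k|\to\infty$ and $k/|k|\to\theta$, then $\sigma_k^{J,+}\to\sigma^J_\theta$ in $\Cc^\infty$.
\end{lemma}

\begin{demo}
Conjugating $P$ by the plane wave gives $\Box\mp2i\nu_kD_{\theta'}$, where $\theta'=\pm k/\nu_k$. Take
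$$\sigma_k^{J,\pm}=\sum_{n=0}^N(\pm2i\nu_k)^{-n}(\Ic\Box)^n\sigma^J_{\theta'} .$$
By \eqref{transport}, the terms cancel in pairs, except $(\pm2i\nu_k)^{-N}\Box(\Ic\Box)^N\sigma^J_{\theta'}$.
\end{demo}

\subsection{What the linear equation can remove}\label{sect-lin}

Fix $T>3L$ and three disjoint compact intervals $J_1<J<J_2$ in $(0,T)$, each of length greater than $L$. Let $I$ be the smallest interval containing them. Let $\eta\in\Cc_c^\infty((0,T))$ be equal to $1$ on $I$.

A function on $[0,T]\times\Omega$ which vanishes near $t=0$ and $t=T$ is expanded as $h=\sum\hat h(\zeta)e_\zeta$, where
$$\zeta=(\tau,k)\in\LL=\tfrac{2\pi}T\ZZ\times\Gamma^*,\qquad e_\zeta=e^{i(\tau t+k\cdot x)} .$$
For a positive function $M$ on $\LL$, we set $\|h\|_M=\sup|\hat h|/M$. We fix an integer $s>d+1$ and put
$$\jp\zeta=1+|\zeta|,\qquad m(\zeta)=\jp\zeta^{-s},\qquad\ell(\zeta)=\tau+\theta\cdot k .$$
Then $m*m\leq Cm$ and $\|h\|_m\leq C\|h\|_{\Cc^s}$.

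The next result removes any source $h$, at the price of a force $\Kc h$ acting everywhere during $J$. This force depends essentially only on the frequencies of $h$ where $\ell$ is large.

\begin{prop}\label{prop-lin}
There are $c_0\in(0,1)$ and linear operators $\Sc$ and $\Kc$ with the following properties. Let $h$ be real and supported in $I\times\Omega$, with $\hat h$ summable. Then $\Sc h$ and $\Kc h$ are real, supported in $I\times\Omega$ and $J\times\Omega$ respectively, and
$$P\Sc h\equiv h+\Kc h,\qquad|\widehat{\Sc h}|\leq C\,m*|\hat h|,\qquad|\widehat{\Kc h}|\leq C\,m*(\Pi|\hat h|).$$
Here $\Pi=1$ on $\Bc=\{\zeta:\ |\ell(\zeta)|\geq c_0|\zeta|\}$ and $\Pi(\zeta)=\jp\zeta^{-s-1}$ elsewhere.
\end{prop}

\begin{demo}
Let $S_k$ solve $S''+(|k|^2+\mu)S=0$ with $S(0)=0$ and $S'(0)=1$. Both $S_k$ and $S_k'$ are bounded on $[-T,T]$, uniformly in $k$. For $t\in[0,T]$, set
$$Y_\zeta(t)=\int_0^{\infty}S_k(t')e^{-i\tau t'}\eta(t-t')\,dt',\qquad
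Z_\zeta(t)=\int_\RR S_k(t')e^{-i\tau t'}\eta(t-t')\,dt' .$$
These families are bounded in $\Cc^\infty$. So is $e_{-\zeta}\partial_t(Z_\zeta e_\zeta)$, which is given by the second integral with $S_k'$ in place of $S_k$. We have $P(Y_\zeta e_\zeta)=\eta e_\zeta$ and $P(Z_\zeta e_\zeta)=0$. Also $Y_\zeta=0$ near $t=0$, and $Y_\zeta=Z_\zeta$ near $t=T$.

Let $\sigma_0(t)$ be smooth, equal to $0$ before $J$ and to $1$ after $J$. With $y_\zeta=Y_\zeta-\sigma_0Z_\zeta$, we get
\begin{equation}\label{mode}
P(y_\zeta e_\zeta)\equiv(\eta+z_\zeta)e_\zeta,
\end{equation}
where $z_\zeta$ is supported in $J\times\Omega$, and $y_\zeta$ and $z_\zeta$ are bounded in $\Cc^\infty$. We keep this choice if $\zeta\in\Bc$ or if $|\zeta|$ is below a large constant. For the other $\zeta$, we arrange that $\jp\zeta^{s+1}z_\zeta$ is bounded in $\Cc^\infty$.

Choose $c_0<1/6$ so small that $k/\nu_k\in\Theta$ whenever $k$ is large and $|\theta\cdot k|\geq(1-6c_0)|k|$. If $\zeta\notin\Bc$, then $|\tau|\leq|\theta\cdot k|+c_0|\zeta|$, and so $|k|\geq|\zeta|/3$. There are two cases.

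If $|\theta\cdot k|<(1-6c_0)|k|$, then $|k|-|\tau|\geq c_0|\zeta|$. Integration by parts in $t'$ shows that the above $z_\zeta$ is $O(|\zeta|^{-\infty})$ in $\Cc^\infty$.

Otherwise, split $S_k(t)=\sin(\nu_kt)/\nu_k$ into two exponentials. This gives $Z_\zeta=Z_\zeta^++Z_\zeta^-$, where $Z^\pm_\zeta$ is bounded in $\Cc^\infty$ and $Z_\zeta^\pm e_\zeta$ is a constant multiple of $e^{i(k\cdot x\mp\nu_kt)}$. We use Lemma \ref{lem-switch} with $N=s+1$ and take
$$y_\zeta=Y_\zeta-\sigma_k^{J,+}Z_\zeta^+-\sigma_k^{J,-}Z_\zeta^- .$$
Then \eqref{mode} holds with the required bound.

Finally, let $\Sc h$ and $\Kc h$ be the real parts of $\sum\hat h(\zeta)y_\zeta e_\zeta$ and $\sum\hat h(\zeta)z_\zeta e_\zeta$. Since $\eta h=h$, the identity and the estimates follow. For $t\notin J$, \eqref{mode} is an equality on all of $\Omega$. Hence $P\Sc h=0$ for $t\notin I$. As $\Sc h$ vanishes near $t=0$ and $t=T$, it is supported in $I\times\Omega$.
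\end{demo}

\section{Proof of Theorem \ref{th-loc}}\label{sect-loc}

Write $f(v)=\mu v+\tilde f(v)$, with $\tilde f(v)=f_qv^q+O(v^{q+2})$, where $q\geq3$ is odd and $f_q\neq0$. We use Section \ref{sect-lin} with
\begin{equation}\label{choice-s}
s=q\big(\Lambda(r+2)+d+2\big),\qquad\text{where }\Lambda=4(q+1)(d+3)+1 .
\end{equation}
The construction has a small parameter $\varepsilon$ and a large parameter $K$. {\it The constants $C$ and $c$ depend on neither of them.}

\step{Step 1: letters and words.}
From each pair $\{\zeta,-\zeta\}\subset\LL$, pick one element with $\ell(\zeta)\leq0$. List these elements as $\zeta_n=(\tau_n,k_n)$, $n\geq1$, with $|\zeta_n|$ non-decreasing. Set $\rho_n=\rho_0\jp{\zeta_n}$, where $\rho_0\geq2$ is so large that $12\sum_{n\geq1}\rho_n^{-d-2}\leq1/2$.

Fix $\vb\in\Gamma^*$ not parallel to $\va$. To the mode $\zeta_n$ we attach three wave vectors
\begin{gather*}
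k_n^1=\lambda_n\va+j_n\vb,\qquad k_n^2=\lambda_n'\va-(q-2)j_n\vb,\\
k_n^3=\big((q-2)\lambda_n+\lambda_n'\big)\va-k_n .
\end{gather*}
The large integers $\lambda_n$, $\lambda_n'$ and $j_n$ are chosen in Step 2. For $i=1,2$, let $\xi_n^i\in\LL$ have space component $k_n^i$ and time component nearest to $-\nu_{k_n^i}$. Define $\xi_n^3\in\LL$, whose space component is $k_n^3$, by
\begin{equation}\label{beat}
(q-2)\xi_n^1+\xi_n^2-\xi_n^3=\zeta_n .
\end{equation}

Products of waves will be indexed by words. A {\it letter} is a symbol $(n,i,\pm)$, with index $n$, type $i\in\{1,2,3\}$, frequency $\pm\xi_n^i$ and size $\rho_n$. A {\it word} $\alpha$ is a finite sequence of letters, possibly empty. We denote by $|\alpha|$ its length, by $\Xi(\alpha)$ the sum of the frequencies of its letters, and by $\rho(\alpha)$ the product of their sizes. By the choice of $\rho_0$,
\begin{equation}\label{count}
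\sum_{|\alpha|=N}\rho(\alpha)^{-d-2}\leq2^{-N} .
\end{equation}
In particular, at most $2X^{d+2}$ words have size at most $X$.

The letters of index $n$ in $\alpha$ form its $n$-th {\it block}. Let $a_n^i$ be the number of letters of type $i$ in this block, counted with their signs. The {\it fast part} of $\alpha$ is the space component of $\Xi(\alpha)$ with the terms $k_n$ omitted:
$$\Phi(\alpha)=\sum_n\Big[\big(a_n^1+(q-2)a_n^3\big)\lambda_n+\big(a_n^2+a_n^3\big)\lambda_n'\Big]\va+\sum_n\big(a_n^1-(q-2)a_n^2\big)j_n\vb .$$
A sum of numbers not smaller than $2$ is at most their product, so
\begin{equation}\label{slow}
|\Xi(\alpha)|\geq|\Phi(\alpha)|-\rho(\alpha).
\end{equation}
The $n$-th block is {\it balanced} if the coefficients of $\lambda_n$, $\lambda_n'$ and $j_n$ in $\Phi(\alpha)$ vanish. A word is balanced if all its blocks are. In a balanced block, $(a_n^1,a_n^2,a_n^3)$ is an integer multiple of $(q-2,1,-1)$. With \eqref{beat}, this gives the following alternative.
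\begin{itemize}
\item[$(*)$] Consider a balanced block of index $n$ with at most $q$ letters. Either it has an even number of letters and $\ell$ vanishes on its total frequency, or it has exactly $q$ letters and its total frequency is $\pm\zeta_n$. In the second case we call it a {\it beat}.
\end{itemize}

\step{Step 2: choice of the frequencies.}

\begin{lemma}\label{lem-freq}
For $K$ large, the integers $\lambda_n,\lambda_n',j_n$ can be chosen so that, for all $n$ and $i$:
\begin{itemize}
\item[(a)] $K\leq|k_n^i|\leq(K\rho_n)^\Lambda$, $\ \big|k_n^i/|k_n^i|-\theta\big|\leq1/K$ and $\ |\ell(\xi_n^i)|\leq C\rho_n$;
\item[(b)] $\big|(q-2)\nu_{k_n^1}+\nu_{k_n^2}-\nu_{k_n^3}+\tau_n\big|\leq1/K$;
\item[(c)] if $n$ is the largest index of an unbalanced block of $\alpha$, and if the letters of $\alpha$ of index at most $n$ form a word of size at most $\rho_n^{q+1}$, then $|\Phi(\alpha)|\geq K\rho_n^{q+1}$.
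\end{itemize}
\end{lemma}

\begin{demo}
We proceed by induction on $n$. Set $H=(K\rho_n)^{(q+1)(d+3)}$. Balanced blocks do not contribute to $\Phi$. So (c) only has to be checked for words with indices at most $n$ and size at most $\rho_n^{q+1}$. There are at most $2\rho_n^{(q+1)(d+2)}$ of them. For each of them with an unbalanced $n$-th block, we make one coordinate of $\Phi(\alpha)$ in the basis $(\va,\vb)$ larger than $CK\rho_n^{q+1}$ in absolute value.

We first choose $\lambda_n$, to treat the words whose fast part involves $\lambda_n$ but not $\lambda_n'$. We then choose $\lambda_n'$ for those involving $\lambda_n'$, and finally $j_n$ for those involving $j_n$. At each choice, one word excludes at most $CK\rho_n^{q+1}$ integers. Therefore every interval of length $H$ contains an admissible value, if $K$ is large.

We take $\lambda_n$ and $\lambda_n'$ in $[H^4,2H^4]$. Let $\vb_\perp$ be the component of $\vb$ orthogonal to $\theta$, and define $j_*\geq0$ by
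$$\frac{|\vb_\perp|^2}{2|\va|}\Big(\frac{q-2}{\lambda_n}+\frac{(q-2)^2}{\lambda_n'}\Big)j_*^2=-\ell(\zeta_n).$$
We take $j_n$ in $[j_*,j_*+H]$. Then $j_n\leq C\rho_n^{1/2}H^2$ and $|j_n^2-j_*^2|\leq C\rho_n^{1/2}H^3$. Taylor's formula gives, up to errors $O(\rho_n^2/H^2)$,
\begin{gather*}
\nu_{k_n^1}\simeq\theta\cdot k_n^1+\frac{j_n^2|\vb_\perp|^2}{2\lambda_n|\va|},\qquad
\nu_{k_n^2}\simeq\theta\cdot k_n^2+\frac{(q-2)^2j_n^2|\vb_\perp|^2}{2\lambda_n'|\va|},\\
\nu_{k_n^3}\simeq\theta\cdot k_n^3 .
\end{gather*}
Thus $(q-2)\nu_{k_n^1}+\nu_{k_n^2}-\nu_{k_n^3}=\theta\cdot k_n-\ell(\zeta_n)+O(\rho_n^2/H)$, which gives (b). The same expansions and \eqref{beat} give the bound on $\ell(\xi_n^i)$. The rest of (a) follows from the sizes of $\lambda_n$, $\lambda_n'$ and $j_n$.
\end{demo}

By (b), the time component of $\xi_n^3$ is also within a bounded distance of $-\nu_{k_n^3}$.

\step{Step 3: a Banach algebra adapted to the waves.}
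Define
\begin{align*}
M(\zeta)&=\sum_\alpha(1+|\alpha|)^{-2}\rho(\alpha)^{-s/q}\,m\big(\zeta-\Xi(\alpha)\big),\\
M'(\zeta)&=\sum_{|\alpha|=q,\ \alpha\text{ not balanced}}\rho(\alpha)^{-s/q}\,\jp{\zeta-\Xi(\alpha)}^{-s-1} .
\end{align*}
By \eqref{count}, we have $m\leq M\leq2$ and $M'\leq1$. Concatenation of words and the inequality $\sum_{a+b=N}(1+a)^{-2}(1+b)^{-2}\leq C(1+N)^{-2}$ give $M*M\leq CM$. Hence
\begin{equation}\label{algebra}
\|h_1h_2\|_M\leq C\|h_1\|_M\|h_2\|_M .
\end{equation}
By (a), $\jp{\Xi(\alpha)}\leq C(K\rho(\alpha))^\Lambda$. With \eqref{choice-s} and \eqref{count}, this yields $\sum\jp\zeta^{r+2}M(\zeta)<\infty$. So functions of finite $M$-norm are of class $\Cc^{r+2}$.

At the frequencies $\xi_n^i$, the weight $M$ is far larger than $m$. The key point is that the two weights are comparable on $\Bc$, where the linear control is of no use.

\begin{lemma}\label{lem-key}
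For $\zeta\in\Bc$, we have $M(\zeta)\leq Cm(\zeta)$ and $M'(\zeta)\leq C\jp\zeta^{-s-1}$.
\end{lemma}

\begin{demo}
Set $R=\jp\zeta$. We may assume that $R$ exceeds a large constant independent of $K$. We sort the words into three classes.

{\it Large words: $\rho(\alpha)\geq R^{q+1/2}$.} By \eqref{count} and \eqref{choice-s}, their contribution to either sum is at most
$$2R^{-(q+1/2)(s/q-d-2)}\leq2R^{-s-1}.$$

{\it Distant words: $|\zeta-\Xi(\alpha)|\geq c_0R/8$.} They contribute at most $CR^{-s}$ to $M$ and at most $CR^{-s-1}$ to $M'$.

{\it The other words.} Let $\alpha$ be one of them and let $N=|\alpha|$. Since $2^N\leq\rho(\alpha)$, we have $N\leq C\log R$. Since $\zeta\in\Bc$ and $\alpha$ is not distant,
$$|\ell(\Xi(\alpha))|\geq c_0R/4\qquad\text{and}\qquad|\Xi(\alpha)|\leq2R .$$
So there is a block, say of index $n$, whose total frequency satisfies $|\ell|\geq c_0R/(4N)$. By (a), this forces
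\begin{equation}\label{dominant}
\rho_n\geq cR/N^2 .
\end{equation}
As $R$ is large, it follows that $\rho(\alpha)<R^{q+1/2}<\rho_n^{q+1}$. In particular, the $n$-th block has at most $q$ letters.

Suppose that this block is unbalanced, and let $n_*\geq n$ be the largest index of an unbalanced block. Then (c) and \eqref{slow} give $|\Xi(\alpha)|\geq(K-1)\rho_{n_*}^{q+1}>2R$, a contradiction. So the block is balanced, and by $(*)$ it is a beat.

A word of length $q$ containing a beat is balanced. Hence this class does not contribute to $M'$. To estimate its contribution to $M$, let $\alpha'$ be the word left after deleting the beat. By \eqref{dominant},
$$\rho(\alpha)^{-s/q}=\rho_n^{-s}\rho(\alpha')^{-s/q}\leq CN^{2s}R^{-s}\rho(\alpha')^{-s/q}.$$
Given $\alpha'$ and $n$, there are at most $CN^q$ possible words $\alpha$. The contribution is therefore at most
$$CR^{-s}\sum_{N\geq q}N^{2s+q}\sum_{|\alpha'|=N-q}\rho(\alpha')^{-s/q}\sum_{n,\pm}m\big(\zeta\mp\zeta_n-\Xi(\alpha')\big).$$
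The last sum is at most $2\sum_\LL m$. By \eqref{count}, the total is at most $CR^{-s}$.
\end{demo}

Lemma \ref{lem-key} shows that $\Pi M\leq Cm$ on all of $\LL$. Proposition \ref{prop-lin} then gives
\begin{equation}\label{SK}
\|\Sc h\|_M\leq C\|h\|_M,\qquad\|\Kc h\|_m\leq C\|h\|_M .
\end{equation}
We also have $\Pi M'/m\leq C/\jp\zeta$. Moreover, for a fixed unbalanced word of length $q$, (c) and \eqref{slow} show that $|\Xi(\alpha)|\to\infty$ as $K\to\infty$. By dominated convergence, $M'(\zeta)\to0$ for each fixed $\zeta$. These two facts imply
\begin{equation}\label{small}
\sup_\LL\,\Pi M'/m\longrightarrow0\qquad\text{as }K\to\infty .
\end{equation}

\step{Step 4: the beats produce a given force.}
Use Lemma \ref{lem-switch} with $N=1$ and set
$$A_k=\sigma_k^{J_1,+}-\sigma_k^{J_2,+},\qquad w_k=A_k\,e^{i(k\cdot x-\nu_kt)},\qquad A=\sigma_\theta^{J_1}-\sigma_\theta^{J_2}.$$
These functions are supported in $I\times\Omega$, and $A=1$ on $J\times\Omega$. By (a), $A_{k_n^i}\to A$ in $\Cc^\infty$ as $K\to\infty$, uniformly in $n$.

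Let $g$ be real and supported in $J\times\Omega$, with $\|g\|_m\leq1$. Write $g=2\operatorname{Re}\sum g_ne_{\zeta_n}$ with $|g_n|\leq m(\zeta_n)$, and define
\begin{equation}\label{def-w}
w=2\varepsilon\operatorname{Re}\sum_n\rho_n^{-s/q}\big(w_{k_n^1}+w_{k_n^2}+\overline{\gamma_n}\,w_{k_n^3}\big),\qquad\gamma_n=\frac{\rho_n^s\,g_n}{q(q-1)f_q} .
\end{equation}
The numbers $\gamma_n$ are bounded. Each $w_{k_n^i}$ is the product of $e_{\xi_n^i}$ by a function bounded in $\Cc^\infty$. Using the words of length one in $M$, together with Lemma \ref{lem-switch}, we get
\begin{equation}\label{est-w}
\|w\|_M\leq C\varepsilon,\qquad Pw\equiv h_w\quad\text{with}\quad\|h_w\|_M\leq C\varepsilon/K,
\end{equation}
where $h_w$ is supported in $I\times\Omega$. We claim that, uniformly in $g$,
\begin{equation}\label{est-beat}
\|\Kc(f_qw^q-\varepsilon^qg)\|_m\leq o(1)\,\varepsilon^q\qquad\text{as }K\to\infty .
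\end{equation}

To see this, expand $f_qw^q$ as a sum over the words of length $q$. The sum over the unbalanced words has Fourier coefficients at most $C\varepsilon^qM'$. By Proposition \ref{prop-lin} and \eqref{small}, its image under $\Kc$ has $m$-norm $o(1)\varepsilon^q$.

Since $q$ is odd, $(*)$ shows that a balanced word of length $q$ is a single beat. For each $n$, there are $q(q-1)$ beats with $(a_n^1,a_n^2,a_n^3)=(q-2,1,-1)$, and the other beats are their conjugates. The balanced words therefore add up to
$$2\varepsilon^q\operatorname{Re}\sum_ng_n\tilde A_ne_{\zeta_n},\qquad\tilde A_n=A_{k_n^1}^{q-2}A_{k_n^2}\overline{A_{k_n^3}}\,e^{i\delta_nt},$$
where $|\delta_n|\leq1/K$ by (b). Now $\tilde A_n\to A^q$ in $\Cc^s$, uniformly in $n$. As $m*m\leq Cm$, this sum differs from $\varepsilon^qA^qg=\varepsilon^qg$ by $o(1)\varepsilon^q$ in the $m$-norm, and hence in the $M$-norm. With \eqref{SK}, this proves \eqref{est-beat}.

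\step{Step 5: the fixed point.}
Let $s_0>s+d/2$. Let $v^0$ and $v^1$ be the uncontrolled solutions whose states are $V_0$ at time $0$ and $V_1$ at time $T$ respectively. With the cut-off $\sigma_0$ used in Proposition \ref{prop-lin}, set
$$v_*=(1-\sigma_0)v^0+\sigma_0v^1,\qquad g_*=\Box v_*+f(v_*).$$
Then $g_*$ is supported in $J\times\Omega$. Once $\varepsilon$ is fixed, we take $\delta$ so small that
$$\|\eta v_*\|_m+\|g_*\|_m\leq\varepsilon^{q+1}.$$

Let $\mathcal X$ be the set of pairs $(g,y)$ of real functions, supported in $J\times\Omega$ and $I\times\Omega$ respectively, with $\|g\|_m\leq1$ and $\|y\|_M\leq\varepsilon^2$. For $(g,y)\in\mathcal X$, define $w$ by \eqref{def-w} and set
$$\Ec=h_w+\tilde f(v_*+w+y)-\tilde f(v_*)-\varepsilon^qg .$$
This function is supported in $I\times\Omega$, and it is unchanged if $v_*$ is replaced by $\eta v_*$. Assume $K\geq\varepsilon^{-q}$. Expanding $\tilde f$ in a power series and using \eqref{algebra} and \eqref{est-w}, we find for small $\varepsilon$
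$$\|\Ec-(f_qw^q-\varepsilon^qg)\|_M\leq C\varepsilon^{q+1},\qquad\|\Ec\|_M\leq C\varepsilon^q .$$
By \eqref{SK} and \eqref{est-beat},
$$\|\Sc\Ec\|_M\leq C\varepsilon^q,\qquad\|\Kc\Ec-g_*\|_m\leq\big(C\varepsilon+o(1)\big)\varepsilon^q .$$
We fix $\varepsilon$ small and then $K$ large. Since $q\geq3$, the map
$$(g,y)\longmapsto\big(\varepsilon^{-q}(\Kc\Ec-g_*),\,-\Sc\Ec\big)$$
sends $\mathcal X$ into itself.

Equip $\mathcal X$ with the norm $\sum|\hat g|+\sum|\hat y|$. It is convex, and it is compact because $m$ and $M$ are summable. The map is continuous. Indeed, $w$ and $h_w$ depend continuously on $g$ by dominated convergence, the norm $\sum|\hat h|$ is an algebra norm, and $\Sc$ and $\Kc$ are bounded for it. Schauder's theorem provides a fixed point.

For this fixed point, the function $v=v_*+w+y$ is of class $\Cc^{r+2}$ and satisfies
$$\Box v+f(v)\equiv g_*+Py+\Ec+\varepsilon^qg\equiv g_*-\Kc\Ec+\varepsilon^qg=0 .$$
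It coincides with $v^0$ before $I$ and with $v^1$ after $I$. So $u=\Box v+f(v)$ is the required control, and Theorem \ref{th-loc} is proved in Case A.\hfill$\square$

\section{Proof of Theorem \ref{th}}\label{sect-glob}

To apply Theorem \ref{th-loc}, we must bring a large state close to zero in a Sobolev norm of high order. Closeness in the energy norm would not be enough.

\begin{prop}\label{prop-app}
Let $f$ and $V_0$ be as in Theorem \ref{th}, and let $T_1>2L$. Then $V_0$ can be driven in time $T_1$ into any $\Cc^\infty$ neighbourhood of $0$, by a smooth control which vanishes outside $\omega$ and near $t=0$ and $t=T_1$.
\end{prop}

Theorem \ref{th} follows at once. Write $T=2T_1+T_2$ with $T_1>2L$ and $T_2>3L$. We drive $V_0$ close to $0$ in time $T_1$. By time reversal, some smooth state close to $0$ is driven exactly to $V_1$ in time $T_1$. Theorem \ref{th-loc} joins these two small states in time $T_2$. It remains to prove Proposition \ref{prop-app}.

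\step{Step 1: the forces which can be simulated.}
Let $Q=(0,T_1)\times\Omega$ and $D=D_\theta$. For $G\in\Cc^\infty(\overline Q)$, consider the smooth solutions on $[0,T_1]$ of
$$\Box v+f(v)=G+u,\qquad V(0)=V_0,\qquad u\in\Cc_c^\infty((0,T_1)\times\omega).$$
Let $\Rc(G)$ be the closure in $\Cc^\infty$ of the set of their final states, and set
$$E=\{g\in\Cc^\infty(\overline Q):\ \Rc(G+cg)\subset\Rc(G)\text{ for all }G\text{ and all }c\in\RR\}.$$
This is a vector space containing $\Cc_c^\infty((0,T_1)\times\omega)$. It is closed in $\Cc^\infty(\overline Q)$, by continuous dependence on the source.

Call a smooth function $b$ {\it invariant} if $Db=0$. Let $\Mc$ be the space of all $g$ such that $bg\in E$ for every invariant $b$, and let
$$\Nc=\{a\in\Cc_c^\infty(Q):\ Da\in\Mc\}.$$
Both spaces are stable under multiplication by invariant functions.

\step{Step 2: averaging.}
In this section, a bar denotes the mean over a $2\pi$-periodic variable $\psi$.

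\begin{lemma}\label{lem-wkb}
Let $a\in\Nc$, and let $F(\psi)$ be smooth and periodic with $\overline F=0$. Let $v_0$ be a smooth solution on $[0,T_1]$ of
\begin{equation}\label{averaged}
\Box v_0+\overline{f(v_0+aF)}=G
\end{equation}
with initial state $V_0$. Then its final state belongs to $\Rc(G)$.
\end{lemma}

\begin{demo}
Let $\varphi=\va\cdot x-|\va|t$ and let $\lambda$ be a large integer. For a profile $U(t,x,\psi)$,
$$\Box\big[U(t,x,\lambda\varphi)\big]=\big(\Box U-2\lambda|\va|D\partial_\psi U\big)(t,x,\lambda\varphi).$$
We look for $U=\sum_{n=0}^N\lambda^{-n}U_n$, with $U_n=v_n(t,x)+W_n(t,x,\psi)$. Here $W_0=aF$, and each $W_n$ has mean zero and vanishes near $t=0$ and $t=T_1$. Let $\phi_n$ be the coefficient of $\lambda^{-n}$ in $f(U)$. For $0\leq n<N$, we require
$$\Box v_n+\overline{\phi_n}=\begin{cases}G&\text{if }n=0,\\0&\text{if }n\geq1,\end{cases}
\qquad2|\va|D\partial_\psi W_{n+1}\equiv\Box W_n+\phi_n-\overline{\phi_n}.$$
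These equations are solved alternately. For $n=0$, the first one is \eqref{averaged}. For $n\geq1$, it is a linear wave equation for $v_n$, which we solve with zero initial data. The right side of the second one has mean zero and vanishes at the times where $W_0,\dots,W_n$ do. We solve it by integrating in $\psi$ and applying the operator $\Ic$ of \eqref{transport}, built on an interval inside $(0,T_1)$. We take $v_N=0$.

The function $v^\lambda=U(t,x,\lambda\varphi)$ has initial state $V_0$. Its final state tends to that of $v_0$ in $\Cc^\infty$. It satisfies
$$\Box v^\lambda+f(v^\lambda)=G+g_\lambda+h_\lambda,\qquad|\partial_x^\beta h_\lambda|\leq C_\beta\lambda^{|\beta|-N},$$
where $g_\lambda$ is the sum of a control and of $-2\lambda|\va|(Da)F'(\lambda\varphi)$. Since $F'(\lambda\varphi)$ is invariant and $Da\in\Mc$, we have $g_\lambda\in E$.

We now remove $h_\lambda$ by solving $\Box y+f(v^\lambda+y)-f(v^\lambda)=-h_\lambda$ with zero data. Fix an integer $l>d/2$, take $N>l$, and set
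$$|y|_\lambda=\sum_{|\beta|\leq l}\lambda^{-|\beta|}\|\partial_x^\beta y\|_{L^2}.$$
We have $|\partial_x^\beta v^\lambda|\leq C_\beta\lambda^{|\beta|}$. The Sobolev and Moser inequalities, written in the variable $\lambda x$, give $|f(v^\lambda+y)-f(v^\lambda)|_\lambda\leq C|y|_\lambda$ as long as $|y|_\lambda\leq\lambda^{-d/2}$. By the energy estimate and Gronwall's lemma, $y$ exists on $[0,T_1]$ for large $\lambda$, and $|y|_\lambda+|y_t|_\lambda\leq C\lambda^{-N}$.

The final state of $v^\lambda+y$ lies in $\Rc(G+g_\lambda)\subset\Rc(G)$. It converges to the final state of $v_0$ in $H^l\times H^l$. Since $l$ is arbitrary and $\Rc(G)$ is closed, the lemma follows.
\end{demo}

\step{Step 3: if $a\in\Nc$, then $a^p\in E$.}
Let $v$ be a smooth solution of $\Box v+f(v)=G+u+ca^p$ with initial state $V_0$, where $u$ is a control. Let $f_p$ be the leading coefficient of $f$. As $p\geq3$ is odd, there is $F\in\Cc_c^\infty((-\pi,\pi))$ with $\int F=0$ and $f_p\int F^p=-2\pi c$. Let $F_n$ be the periodic function equal to $n^{1/p}F(n\psi)$ on $(-\pi,\pi)$. Then
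$$\overline{F_n}=0,\qquad\overline{F_n^j}\to0\quad\text{for }1<j<p,\qquad f_p\overline{F_n^p}=-c .$$
So the polynomial $z\mapsto\overline{f(z+aF_n)}$ converges to $f(z)-ca^p$, with coefficients converging in $\Cc^\infty(\overline Q)$. For large $n$, equation \eqref{averaged} with profile $F_n$ and source $G+u$ thus has a solution on $[0,T_1]$, and this solution converges to $v$. By Lemma \ref{lem-wkb}, the final state of $v$ belongs to $\Rc(G+u)=\Rc(G)$. Hence $a^p\in E$.

\step{Step 4: saturation.}
Choose $\delta>0$ such that $2L+4\delta<T_1$ and such that the uncontrolled solution $v^0$ with data $V_0$ exists on $[0,L+3\delta]$. Set
$$J_0=(L+2\delta,L+3\delta),\qquad A=\sigma_\theta^{[\delta,L+2\delta]}-\sigma_\theta^{[L+3\delta,2L+4\delta]} .$$
Then $DA$ is a control, so $A\in\Nc$. Also $A=1$ on $J_0\times\Omega$.

If $a\in\Nc$ and $b$ is invariant, Step 3 gives $(A+cba)^p\in E$ for all real $c$. Taking the coefficient of $c$, we obtain
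\begin{equation}\label{polar}
a\in\Nc\quad\Longrightarrow\quad A^{p-1}a\in\Mc .
\end{equation}
Let $B$ solve $DB=A^{p-1}$ with $B=0$ at $t=0$. We have
$$D(AB^{n+1})=(DA)B^{n+1}+(n+1)A^{p-1}(AB^n),$$
and the first term on the right is a control. By \eqref{polar} and induction, $AB^n\in\Nc$ and $A^pB^n\in\Mc$ for all $n$. Since $E$ is closed, polynomial approximation gives
$$A^p\,\Psi(B,x-t\theta)\in E\qquad\text{for every }\Psi\in\Cc^\infty(\RR\times\Omega).$$
Along the lines of direction $(1,\theta)$, the function $B$ is non-decreasing, because $p-1$ is even. Its derivative is positive for $t\in J_0$. So $(t,x)\mapsto(B,x-t\theta)$ maps $J_0\times\Omega$ diffeomorphically onto an open set, which is disjoint from the image of the rest of $\overline Q$. Every function in $\Cc_c^\infty(J_0\times\Omega)$ is therefore of the above form, and
\begin{equation}\label{satur}
\Cc_c^\infty(J_0\times\Omega)\subset E .
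\end{equation}

\step{Step 5: conclusion.}
Let $\sigma(t)$ go smoothly from $1$ to $0$ within a compact subinterval of $J_0$. The function $v=\sigma v^0$ joins $V_0$ to $0$, and $g=\Box v+f(v)$ belongs to $E$ by \eqref{satur}. Hence $0\in\Rc(g)\subset\Rc(0)$. This proves Proposition \ref{prop-app}, and Theorem \ref{th} in Case A.\hfill$\square$

\section{Dirichlet boundary conditions}\label{sect-B}

In Case B, we work on the torus $\Omega'\times\RR/2\pi\ZZ$, with control region $\omega'\times\RR/2\pi\ZZ$. We look for solutions which are odd under the reflection $\iota:x_d\mapsto-x_d$. This symmetry is preserved by the equation, since $f$ is odd. We take $\chi_0$ independent of $x_d$. As $\iota\theta=\theta$, the functions $\sigma_\theta^J$ do not depend on $x_d$, and $\ell\circ\iota=\ell$.

\step{Changes in Section \ref{sect-loc}.}
We take $\vb=(0,\dots,0,1)$ and add mirrored letters, with frequencies $\pm\iota\xi_n^i$. There are now twelve letters of each index, which was allowed for in the choice of $\rho_0$. A mirrored letter is counted in $a_n^i$ like the original one. It contributes to the coefficient of $j_n$ in $\Phi$ with the opposite sign. Balanced blocks are defined as before, by the vanishing of the three coefficients.

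In a balanced block, $(a_n^1,a_n^2,a_n^3)$ is still a multiple of $(q-2,1,-1)$. In a beat, the vanishing of the coefficient of $j_n$ means that the $q-1$ letters of types 1 and 2 are either all mirrored or all unmirrored. Their total frequency is the same in both cases. So $(*)$ still holds, except that a beat now has frequency $\pm\zeta_n$ or $\pm\iota\zeta_n$. Lemmas \ref{lem-freq} and \ref{lem-key} hold with the same proofs, the last sum in the proof of Lemma \ref{lem-key} being at most doubled.

The weights $m$, $M$ and $\Pi$ are invariant under $\iota$. We may thus restrict $\mathcal X$ to odd functions, and replace $\Sc h$ and $\Kc h$ by their odd parts. We replace $w$ by $w-w\circ\iota$. Since $q-1$ is even, the beats then add up to $2\varepsilon^q(g-g\circ\iota)=4\varepsilon^qg$, up to $o(1)\varepsilon^q$. After dividing $\gamma_n$ by $4$, we recover \eqref{est-w} and \eqref{est-beat}. Step 5 is unchanged.

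\step{Changes in Section \ref{sect-glob}.}
All sources, amplitudes and profiles are taken odd in $x_d$, and invariant functions are taken even. Steps 1 to 3 are unchanged. In Step 4, we multiply $A$ by $\sin x_d$. The same argument shows that $E$ contains the odd functions of $\Cc_c^\infty(J_0\times\{\sin x_d\neq0\})$. Being closed, $E$ contains all the smooth odd functions which have compact time support in $J_0$ and vanish to infinite order at $x_d=0$ and $x_d=\pi$.

In Step 5, we must therefore make $g$ flat on these two walls. Consider the wall $x_d=0$, the other one being similar, and write the equation as $\partial_d^2v=v_{tt}-\Delta_{x'}v+f(v)$. A formal series $\sum c_n(t,x')x_d^{2n+1}$ solves it if and only if each $c_n$ is a certain polynomial, without constant term, in $c_0$ and its derivatives. Take $c_0=\sigma\,\partial_dv^0|_{x_d=0}$. The resulting series agrees with the Taylor series of $\sigma v^0$ outside the interval where $\sigma$ varies. By Borel's lemma, we can add to $\sigma v^0$ an odd function supported in this interval, so that the sum has the required Taylor series. Then $g$ is flat on the walls, and we conclude as before. This proves Theorems \ref{th} and \ref{th-loc} in Case B.

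\step{Proof of Corollary \ref{coro}.}
Close the rectangle into a cylinder, with $\Omega'=\RR/(b-a)\ZZ$ and $\omega'=\Omega'\setminus[a',b']$. Any $L>b'-a'$ satisfies \eqref{hyp-L}. Let $\chi(x_1)$ and $\tilde\chi(x_1)$ belong to $\Cc_c^\infty((a,b))$, with $\chi=1$ near $[a',b']$ and $\tilde\chi=1$ on the support of $\chi$. Extend them by zero outside the rectangle. Theorem \ref{th} gives a solution $\tilde v$ on the cylinder joining $\chi V_0$ to $\chi V_1$. Let $z$ be any smooth function, compactly supported in $[0,T]\times\Omega$, with states $V_0$ at time $0$ and $V_1$ at time $T$. Then $v=\tilde\chi\tilde v+(1-\chi)z$ joins $V_0$ to $V_1$, vanishes on $\partial\Omega$, and solves the uncontrolled equation outside $\omega$.\hfill$\square$

\section{Discussion}\label{sect-disc}

{\it The nonlinearity is essential.} Let $f$ be linear, and assume that a ray of length $T$ misses $\overline\omega$. For a small ball in a torus, this happens for every $T$. Suppose that all smooth states could be reached from $0$ in time $T$. By Baire's theorem, the states reached with controls of norm at most some constant would be dense in a $\Cc^\infty$ neighbourhood of $0$. By duality, there would be $N$ and $C$ such that
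$$\|(\phi,\phi_t)(T)\|_{H^{-N}\times H^{-N}}\leq C\|\phi\|_{L^\infty((0,T),L^2(\omega))}$$
for all free solutions $\phi$. For a beam of frequency $\lambda$ along the ray \cite{Ralston}, the left side is at least a power of $\lambda$, whereas the right side is $O(\lambda^{-\infty})$. So (EC) fails. In contrast, for $d=2$ or $3$, it holds for $f(v)=cv^3$ with any $c>0$, in a time independent of $c$.

\medskip

{\it Some smoothness of the data is necessary.} For instance, if $d=2$, any solution of finite energy has $f(v)\in H^{1/2}_{loc}$. A singularity at the level $H^{3/2}$ then propagates along any ray which misses $\overline\omega$, whatever the control. Hence Theorem \ref{th} cannot hold for all states of finite energy. We have not tried to optimise $s_0$, nor the time $7L$. We also do not know whether the control can be taken of class $\Cc^\infty$, rather than of class $\Cc^r$ for any prescribed $r$.

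\medskip

{\it Other nonlinearities.} The proof of Lemma \ref{lem-wkb} applies to any smooth $f$. Consider the sine-Gordon equation, $f=\sin$, in Case A with $d\leq3$. Take $F(\psi)=z_0\cos\psi$, where $z_0$ is a zero of the Bessel function of order $0$. Take $a=A$, now equal to $1$ on a time interval longer than $2L$. On this interval, \eqref{averaged} is the linear wave equation, which is approximately controllable in $\Cc^\infty$ by Holmgren's theorem. So the conclusion of Proposition \ref{prop-app} holds for $T_1>4L$. With Theorem \ref{th-loc}, this gives (EC) for $T>11L$.

\medskip

{\it Other geometries.} Our proofs rely on flatness, through Fourier series and through a family of parallel rays which all meet $\omega$. On a curved manifold, such a family may develop caustics. In a general domain, it also crosses its own reflections. Whether (EC) holds for the cubic equation on every compact connected manifold of dimension two or three, from every open set, remains open.

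\end{document}
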